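\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathscr A}
\newcommand{\cC}{\mathscr C}
\newcommand{\cE}{\mathscr E}
\newcommand{\cW}{\mathscr W}
\newcommand{\cX}{\mathscr X}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\tr}{tr}
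\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\dv}{div}
\newcommand{\step}[1]{\par\medskip\noindent\underline{Step #1}. }

\begin{document}

\title[Failure of the local-global principle for cycles]
{Failure of the local-global principle for cycles of intermediate dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
The Brauer--Manin pairing for zero-cycles on a variety over a number field extends to cycles of any dimension. Colliot-Th\'el\`ene conjectured that the resulting reciprocity law is the only obstruction to approximating local cycles by a global cycle in \'etale cohomology \cite[\S2]{CT}. We show that this is false over every number field and in every codimension strictly between that of divisors and that of zero-cycles (the notation is collected in Section~\ref{notation}).

\medskip
Let $X$ be a smooth, projective, geometrically integral variety of dimension $d$ over a number field $k$, and let $i+j=d+1$. For a field $K\supset k$, the cycle class, the cup product and the trace give a pairing
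\[
\langle\ ,\ \rangle\colon \CH^i(X_K)\times H^{2j}(X,\Q/\Z(j))\longrightarrow H^2(K,\Q/\Z(1))=\Br(K).
\]
A family $(z_v)\in\prod_v\CH^i(X_{k_v})$ is \emph{orthogonal} if the finite sum $\sum_v\inv_v\langle z_v,\xi\rangle$ vanishes for every $\xi\in H^{2j}(X,\Q/\Z(j))$. The conjecture asserts that, for an orthogonal family and an integer $n\ge1$, some $z\in\CH^i(X)$ has the same class as $z_v$ in $H^{2i}(X_{k_v},\mu_n^{\otimes i})$ for all finite places~$v$.

For a prime $\ell$, we call $(z_v)$ \emph{$\ell$-exceptional} if it satisfies the following conditions:
\begin{itemize}
\item[(a)] it is orthogonal, and $z_v=0$ for all archimedean $v$;
\item[(b)] there is a finite set $T$ of finite places such that no $z\in\CH^i(X)$ has the same class as $z_v$ in $H^{2i}(X_{k_v},\mu_\ell^{\otimes i})$ for all $v\in T$.
\end{itemize}

\begin{thmABC}[All intermediate codimensions]\label{thmA}
Let $k$ be a number field and let $2\le i\le d-1$. Then some smooth, projective, geometrically integral $k$-variety of dimension $d$ carries a $2$-exceptional family of cycles of codimension~$i$. In particular, the conjecture fails for one-cycles on a threefold over~$\Q$.
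\end{thmABC}

Inverting a finite set of primes does not repair the conjecture.

\begin{thmABC}[Odd primes]\label{thmB}
Let $k$ be a number field, $\ell$ an odd prime and $2\le i\le d-2\ell+1$. Then some smooth, projective, geometrically integral $k$-variety of dimension $d$ carries an $\ell$-exceptional family of cycles of codimension~$i$.
\end{thmABC}

Both theorems are unconditional. They also disprove the version of the conjecture with finite coefficients \cite[Conj.~1.2]{HL}, since an orthogonal family is orthogonal to $H^{2j}(X,\mu_n^{\otimes j})$ for every~$n$. They say nothing about the cases $i=1$ and $i=d$.

By S.~Saito's Poitou--Tate sequence for varieties \cite{Sa1}, the classes modulo $n$ of an orthogonal family come from a global cohomology class. The question is whether this class can be chosen algebraic. For curves the answer is positive if the Tate--Shafarevich group of the Jacobian is finite \cite[\S7]{Sa2}, \cite[\S3]{CT}. For zero-cycles there are many further positive results, see \cite{HW}. Haas and L\"uders \cite{HL} proved an analogue for the higher Chow groups $\CH^{d+1}(X,a)$.

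In the negative direction, the closest work known to us is that of Scavia--Suzuki \cite{SS} and Benoist \cite{Be}. They use the Steenrod operations of Atiyah--Hirzebruch \cite{AH} to find non-algebraic, geometrically trivial classes over finite fields. Our classes have to be algebraic over every completion, so we need an obstruction which is invisible locally. The new point is that such an obstruction exists in the ideal class group. For one-cycles it comes from the fact that the self-intersection of a $2$-torsion line bundle on an arithmetic surface is a square in the class group. This is a form of Deligne's description of the intersection pairing by determinants of cohomology \cite{De}; see \cite{CSZ} for related parity statements. The local cycles come from an element of the Tate--Shafarevich group of an elliptic curve, which parametrizes double fibres of a genus one fibration. For odd $\ell$ we apply Steenrod operations to an integral model of the product of an elliptic curve and a Godeaux--Serre variety. Similar products were used by Benoist--Ottem \cite{BO} for the integral Hodge conjecture.

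We first construct the examples over a finite extension of the given field. This extension is removed in Section~\ref{basefield}.

\section{Notation and conventions}\label{notation}

All fields of definition have characteristic zero, and cohomology with torsion coefficients is \'etale cohomology. A \emph{variety} is a smooth, projective, equidimensional scheme over a field; it need not be geometrically connected. The definitions of orthogonal and exceptional families make sense in this generality. We write

\begin{itemize}
\item $k$ for a number field, $k_v$ for its completion at $v$, and $\cO_v$ for the ring of integers of $k_v$ if $v$ is finite
\item $\ell$ for a prime number
\item $S$ for a finite set of places containing the archimedean ones and those above $\ell$, and $\cO_S$ for the ring of $S$-integers
\item $\bar X$ for the base change of a variety $X$ to an algebraic closure
\item $\cl\colon\CH^i(X)\to H^{2i}(X,\mu_\ell^{\otimes i})$ for the cycle class modulo $\ell$
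\item $\tr\colon H^{a+2d}(X,\mu_n^{\otimes (b+d)})\to H^a(K,\mu_n^{\otimes b})$ for the trace of a $K$-variety of dimension $d$
\item $\alpha(D)=\sum_P n_P\cores_{K(P)/K}(\alpha|_P)$ for the value of a cohomology class or Brauer class $\alpha$ on a zero-cycle $D=\sum n_P[P]$.
\end{itemize}

\noindent
For $\alpha\in H^a(X,\mu_\ell^{\otimes b})$ the projection formula gives
\begin{equation}\label{eval}
\alpha(D)=\tr(\cl(D)\cup\alpha).
\end{equation}
A correspondence $\Gamma$ between varieties acts compatibly on Chow groups and on cohomology, and
\begin{equation}\label{adj}
\langle\Gamma_*z,\xi\rangle=\langle z,\Gamma^*\xi\rangle .
\end{equation}

We identify $\mu_2$ with $\Z/2\Z$. If $Y$ is smooth and integral with function field $F$, then $H^1(Y,\mu_2)$ injects into $F^\times/F^{\times2}$. A function $h$ with $\dv(h)=2D$ defines an element $(h)\in H^1(Y,\mu_2)$, whose image in $\Pic(Y)$ is the class of~$D$.

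\section{Some Kummer classes}

The finite group $H^1(\cO_S,\mu_\ell)$ consists of the classes $u\in k^\times/k^{\times\ell}$ such that $u\cO_S=\mathfrak a^\ell$ for a fractional ideal $\mathfrak a$. Sending $u$ to the class of $\mathfrak a$ defines a homomorphism
\[
\partial\colon H^1(\cO_S,\mu_\ell)\longrightarrow\Pic(\cO_S).
\]
Up to sign, it is the map induced by $\mu_\ell\subset\mathbb G_m$.

\begin{definition}
A class $u\in H^1(\cO_S,\mu_\ell)$ is \emph{special} if it is trivial over $k_v$ for all $v\in S$ and $\partial u\notin\ell\Pic(\cO_S)$.
\end{definition}

\begin{lemma}\label{special}
Let $k_1\supset\mu_\ell$ be a number field and $S_1$ a set of places of $k_1$ as in Section~\ref{notation}. There is an extension $k/k_1$ of degree $\ell$ which has a special class with respect to the set $S$ of places above~$S_1$.
\end{lemma}

\begin{proof}
By Dirichlet's theorem for ray classes, there are integers $\pi_1,\pi_2$ of $k_1$ which generate distinct prime ideals outside $S_1$, are $\ell$-th powers at all places of $S_1$, and are such that $\pi_2$ is not an $\ell$-th power modulo~$\pi_1$. Put $k=k_1(\sqrt[\ell]{\pi_1\pi_2})$. Then $\pi_1$ is totally ramified in $k$. Hence $\pi_1\cO_S=\mathfrak a^\ell$ for a prime ideal $\mathfrak a$ with the same residue field as~$\pi_1$.

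Consider $M=k(\sqrt[\ell]{\pi_1})=k(\sqrt[\ell]{\pi_2})$. All places of $S$ split completely in $M$. The other places are unramified, because at each of them $\ell$ and one of $\pi_1,\pi_2$ are units. By the choice of $\pi_2$, the extension $M/k$ has degree $\ell$ and $\mathfrak a$ is inert. Thus the Artin map $\Pic(\cO_S)\to\Gal(M/k)\cong\Z/\ell\Z$ does not vanish on $\mathfrak a$, and $u=\pi_1$ is special.
\end{proof}

\begin{lemma}\label{T}
If $\mu_\ell\subset k$, there is a finite set $T$ of places outside $S$ such that
\[
H^1(\cO_S,\mu_\ell)\longrightarrow\prod_{v\in T}H^1(k_v,\mu_\ell)
\]
is injective.
\end{lemma}

\begin{proof}
For each of the finitely many nontrivial classes $u$, choose a place outside $S$ which is inert in $k(\sqrt[\ell]{u})$.
\end{proof}

\section{Orthogonal families}

Let $E$ be an elliptic curve over $k$ with origin $O$ and with a smooth projective model $\cE$ over $\cO_S$. Let $\psi\in H^1(\cE,\Z/\ell\Z)$, and let $u\in H^1(\cO_S,\mu_\ell)$ be trivial at all places of $S$. We consider the class $u\cup\psi\in H^2(\cE,\mu_\ell)$.

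\begin{lemma}\label{Dv}
For every place $v$ there is a divisor $D_v$ of degree zero on $E_{k_v}$ with
\[
\cl(D_v)=u\cup\psi\quad\text{in }H^2(E_{k_v},\mu_\ell).
\]
We can take $D_v=0$ for $v\in S$.
\end{lemma}

\begin{proof}
For $v\in S$ the class $u\cup\psi$ vanishes over $k_v$. For $v\notin S$, the Brauer group of $\cE\otimes\cO_v$ equals that of the closed fibre \cite[Thm.~3.1]{Gr}. It is zero, since this fibre is a smooth projective curve over a finite field. By the Kummer sequence, $u\cup\psi=\cl(D)$ for a divisor $D$ on $E_{k_v}$. This class vanishes over $\bar k_v$, so $\ell$ divides $\deg D$. We put $D_v=D-(\deg D)[O]$.
\end{proof}

We fix such divisors $D_v$.

\begin{proposition}\label{orth}
Let $X$ be a $k$-variety and $\Phi\in\CH^2(E\times X)$. Assume that
\[
\ell\,\Phi_*(D)=0\quad\text{in }\CH^2(X_K)
\]
for every field $K\supset k$ and every divisor $D$ of degree zero on $E_K$. Then the family $(\Phi_*D_v)$ is orthogonal.
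\end{proposition}

\begin{proof}
Let $\xi\in H^{2j}(X,\Q/\Z(j))$, where $j=\dim X-1$. Let $b'\in\Br(E)$ be the image of $\Phi^*\xi\in H^2(E,\Q/\Z(1))$, and put $b=b'-b'(O)$. By (\ref{adj}),
\[
\langle\Phi_*D,\xi\rangle=b(D)
\]
for all $K$ and all divisors $D$ of degree zero on $E_K$. We apply this to $K=k(E)$ and $D=[\eta]-[O]$, where $\eta$ is the generic point. The assumption gives $\ell\, b(\eta)=0$. Since $\Br(E)\to\Br(k(E))$ is injective, we obtain $\ell b=0$.

Hence $b$ lifts to $\tilde b\in H^2(E,\mu_\ell)$. By (\ref{eval}) and Lemma~\ref{Dv}, $b(D_v)$ is the localization at $v$ of the global class
\[
\tr(u\cup\psi\cup\tilde b)\in H^2(k,\mu_\ell)\subset\Br(k).
\]
The sum of the local invariants of this class is zero.
\end{proof}

Exceptional families can be moved by correspondences.

\begin{lemma}\label{transfer}
Let $X$, $X'$ be $k$-varieties. Let $\Gamma$ be a correspondence from $X$ to $X'$ and $\Gamma'$ a correspondence from $X'$ to $X$, both defined over $k$, such that the composite
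\[
\CH^i(X_{k_v})\xrightarrow{\Gamma_*}\CH^{i'}(X'_{k_v})\xrightarrow{\Gamma'_*}\CH^i(X_{k_v})
\]
is the identity modulo $\ell$ for all $v$. If $(z_v)$ is $\ell$-exceptional, then so is $(\Gamma_*z_v)$.

In particular, if $X$ carries an $\ell$-exceptional family of codimension $i$, then $X\times\bP^m$ carries one of codimension $i+c$ for $0\le c\le m$.
\end{lemma}

\begin{proof}
The family $(\Gamma_*z_v)$ is orthogonal by (\ref{adj}). If $z'\in\CH^{i'}(X')$ has the class $\cl(\Gamma_*z_v)$ at all $v\in T$, then $\Gamma'_*z'$ has the class $\cl(z_v)$ at all $v\in T$. This proves the first assertion. For the second, let $H$ be the hyperplane class of $\bP^m$ and take $\Gamma_*z=z\times H^c$ and $\Gamma'_*z'=\mathrm{pr}_{X*}(z'\cdot H^{m-c})$.
\end{proof}

\section{A parity property}

In this section $\ell=2$. Let $X$ be a $k$-variety and $\tau\in H^1(X,\mu_2)$, and let $L$ be the associated $2$-torsion line bundle. For $K\supset k$ we define
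\[
e_K\colon\CH_1(X_K)\longrightarrow H^1(K,\mu_2)=K^\times/K^{\times2},\qquad e_K(z)=\tau\big(c_1(L)\cap z\big).
\]
By (\ref{eval}), we have
\begin{equation}\label{ecoh}
e_K(z)=\tr\big(\cl(z)\cup\cl(L)\cup\tau\big).
\end{equation}
Thus $e_K(z)$ depends only on $\cl(z)$ and is compatible with extension of~$K$.

\begin{proposition}\label{parity}
Assume that $\tau$ extends to a class in $H^1(\cX,\mu_2)$, where $\cX$ is a projective $\cO_S$-scheme with generic fibre $X$. Then, for all $z\in\CH_1(X)$,
\[
e_k(z)\in H^1(\cO_S,\mu_2)\quad\text{and}\quad \partial\, e_k(z)\in2\Pic(\cO_S).
\]
\end{proposition}

\begin{proof}
We keep the names $\tau$ and $L$ for the extensions to $\cX$. We may assume that $z$ is the class of an integral curve. Its closure $\cC$ in $\cX$ is an integral scheme of dimension two. Let $\sum n_W[W]$ be the Weil divisor of a nonzero rational section $\sigma$ of $L|_\cC$.

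If $W$ is horizontal, its normalization is the spectrum of the integral closure $R_W$ of $\cO_S$ in the number field $k(W)$. By definition,
\[
e_k(z)=\prod_{W\text{ horizontal}}N_{k(W)/k}\big(\tau|_{R_W}\big)^{n_W}.
\]
Hence $e_k(z)$ lies in $H^1(\cO_S,\mu_2)$. Since $\partial$ commutes with norms,
\begin{equation}\label{de}
\partial\, e_k(z)=\sum_{W\text{ horizontal}}n_W\,N_{R_W/\cO_S}\big(L|_{R_W}\big).
\end{equation}

We compute the right hand side in the Grothendieck group $G_0(\cC)$ of coherent sheaves. Let $\lambda$ be multiplication by $[L]-1$ on this group. It kills the classes of sheaves with finite support, and $\lambda^2=-2\lambda$ because $L^{\otimes2}$ is trivial. Choose a nonzero ideal $I\subset\cO_\cC$ with $\sigma I\subset L|_\cC$. Then $\lambda[\cO_\cC]=[L|_\cC/\sigma I]-[\cO_\cC/I]$. Comparing lengths in codimension one, we see that this equals $\sum n_W[\cO_W]$ modulo classes with finite support. Applying $\lambda$ again gives
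\begin{equation}\label{G0}
-2\lambda[\cO_\cC]=\sum_W n_W\,\lambda[\cO_W].
\end{equation}

Now we apply the homomorphism
\[
\delta=\det R\Gamma(\cC,-)\colon G_0(\cC)\longrightarrow K_0(\cO_S)\longrightarrow\Pic(\cO_S).
\]
If $W$ lies over a closed point $\mathfrak p$, then the image of $\lambda[\cO_W]$ in $K_0(\cO_S)$ is $\deg(L|_W)\cdot[\cO_S/\mathfrak p]$. This is zero because $L$ is torsion. If $W$ is horizontal, then $[\cO_W]$ differs from the class of its normalization by a class with finite support. Therefore
\[
\delta(\lambda[\cO_W])=\det\nolimits_{\cO_S}(L|_{R_W})-\det\nolimits_{\cO_S}(R_W)=N_{R_W/\cO_S}(L|_{R_W}).
\]
From (\ref{de}) and (\ref{G0}) we obtain $\partial\, e_k(z)=-2\,\delta(\lambda[\cO_\cC])$.
\end{proof}

\section{The threefold}

We need a threefold with a family of $2$-torsion one-cycles on which $e$ is not constant.

\begin{proposition}\label{threefold}
There exist a geometrically integral threefold $X$ over $\Q$ with a rational point, an elliptic curve $E$ over $\Q$, classes $\tau\in H^1(X,\mu_2)$ and $\varphi,\psi\in H^1(E,\mu_2)$ with $\tr(\psi\cup\varphi)\ne0$ in $\Z/2\Z$, and a correspondence $\Phi\in\CH^2(E\times X)$ such that
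\begin{equation}\label{twoprop}
2\,\Phi_*(D)=0\quad\text{in }\CH^2(X_K),\qquad e_K(\Phi_*D)=\varphi(D)
\end{equation}
for every field $K\supset\Q$ and every divisor $D$ of degree zero on~$E_K$.
\end{proposition}

\begin{proof}
We construct $X$ as a genus one fibration with double fibres over a rational surface.

\step1 The base surface. Let $U=\mathbb A^1\smallsetminus\{0,-1/16\}$, with coordinate $s$. Let $B^\circ\to U$ be the elliptic curve with Weierstrass equation
\[
b^2+ab-sb=a^3-sa^2
\]
in the coordinates $a,b$. Its discriminant is $s^4(1+16s)$. We choose a smooth projective compactification $B$ of $B^\circ$ on which $s$ extends to a morphism to $\bP^1$. The equation is linear in $s$, so $\Q(B)=\Q(a,b)$. By the birational invariance of $\CH_0$,
\begin{equation}\label{rational}
\deg\colon\CH_0(B_K)\longrightarrow\Z\quad\text{is an isomorphism for all }K.
\end{equation}

Let $O$ be the zero section, $P=(0,0)$ and $P'=(s,0)$. On $B^\circ$ we have $\dv(b)=2P+P'-3O$ and $\dv(a-s)=2P'-2O$. Hence the function
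\[
f=b^2/(a-s)
\]
has divisor $4P-4O$ on $B^\circ$.

Let $E$ be the fibre $s=3$. We put $\varphi=(f|_E)=(a-3)$ and $\psi=(a+1)$. These classes correspond to the two distinct points $(3,0)$ and $(-1,2)$ of order two. The cup product on $H^1(\bar E,\Z/2\Z)$ is alternating and nondegenerate, so $\tr(\psi\cup\varphi)\ne0$.

\step2 An elliptic curve over $B^\circ$. The curve
\[
y^2=x^3+fx
\]
over $\Q(B)$ extends to an elliptic curve $\cA\to B^\circ$. Indeed, locally on $B^\circ$ we can write $f=h^4f_0$ with a rational function $h$ and a unit $f_0$. The smooth Weierstrass curves
\begin{equation}\label{localeq}
y_0^2=x_0^3+f_0x_0,\qquad x=h^2x_0,\quad y=h^3y_0,
\end{equation}
glue, because $h$ is unique up to a unit. The divisor of $x_0$ is twice the difference of the section $(0,0)$ and the zero section. So $\dv(x)$ is divisible by two, and we have a class $(x)\in H^1(\cA,\mu_2)$.

\step3 The double cover. Put $g=(s-3)/(s-1)$, and let $X^\circ$ be the normalization of $\cA$ in $\Q(\cA)(\sqrt{gx})$. Locally on $\cA$, the function $x$ is a unit times a square. Hence $X^\circ\to\cA$ is \'etale away from the smooth divisors $s=3$ and $s=1$. Near these it has local equations
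\begin{equation}\label{double}
w^2=(s-3)\cdot\text{unit},\qquad w^2=(s-1)\cdot\text{unit}.
\end{equation}
Thus $X^\circ$ is smooth, geometrically integral and projective over $B^\circ$. By resolution of singularities, it has a smooth projective compactification $X$ with a morphism $\pi\colon X\to B$ such that $\pi^{-1}(B^\circ)=X^\circ$.

Let $F$ and $F'$ be the reduced fibres of $X$ over $s=3$ and $s=1$. They lie in $X^\circ$, and $\dv(g)=2F-2F'$ on $X$. We put
\[
\tau=(g)\in H^1(X,\mu_2).
\]
Since $gx$ is a square on $X$, the restriction of $\tau$ to $X^\circ$ is the pullback of $(x)$.

The map $F\to\cA|_E$ is an isomorphism. In particular, $X(\Q)\ne\varnothing$. We let $\Phi$ be the class of $F$, embedded in $E\times X$ by $\pi$ and the inclusion. For a closed point $Q$ of $E_K$, we have $\Phi_*[Q]=[C_Q]$, where $C_Q\cong\cA_Q$ is the fibre of $F_K\to E_K$. The morphism $\pi$ is flat over $B^\circ$, and (\ref{double}) shows that $\pi^*[Q]=2[C_Q]$. Hence $2\Phi_*D=\pi^*D$, where on the right we regard $D$ as a zero-cycle on $B_K$. If $\deg D=0$, this vanishes by (\ref{rational}).

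\step4 The value of $e$. Let $\kappa$ be the residue field of $Q$. By (\ref{localeq}), $C_Q$ is the curve $y_0^2=x_0^3+cx_0$ over $\kappa$, where $c=f_0(Q)$. The class of $c$ in $\kappa^\times/\kappa^{\times2}$ is $\varphi|_Q$. By Step~3, the restriction of $\tau$ to $C_Q$ is $(x_0)$. Therefore $L|_{C_Q}$ is given by the divisor $[(0,0)]-[\infty]$. Modulo squares in the function field of $C_Q$ we have
\[
x_0\equiv x_0^2+c\equiv 1+cx_0^{-2}.
\]
So $\tau$ has the value $c$ at $(0,0)$ and the value $1$ at $\infty$. We conclude that
\[
e_K(\Phi_*[Q])=N_{\kappa/K}(c)=\varphi([Q]).
\]
The second formula of (\ref{twoprop}) follows by additivity.
\end{proof}

\section{Proofs of Theorems A and B}

We prove the following two statements. Together with Lemma~\ref{transfer} and Proposition~\ref{descent} below, they imply Theorems \ref{thmA} and \ref{thmB}.

\begin{theorem}\label{A'}
Let $X$ be the threefold of Proposition~\ref{threefold}. Every number field $k_1$ has a quadratic extension $k$ such that $X_k$ carries a $2$-exceptional family of codimension two.
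\end{theorem}

\begin{proof}
We choose $S_1$ so large that $\tau$ extends to a projective model of $X$ and $\psi$ extends to a smooth projective model of $E$ over the ring of $S_1$-integers of $k_1$. Let $k$, $S$ and a special class $u$ be given by Lemma~\ref{special}. Let $T$ be as in Lemma~\ref{T} and $D_v$ as in Lemma~\ref{Dv}. We put $z_v=\Phi_*D_v$.

The family $(z_v)$ vanishes at the places of $S$. It is orthogonal by Proposition~\ref{orth} and (\ref{twoprop}). Moreover, for all $v$,
\[
e_{k_v}(z_v)=\varphi(D_v)=\tr(u\cup\psi\cup\varphi)=u\quad\text{in }H^1(k_v,\mu_2).
\]
Suppose that $z\in\CH^2(X_k)$ has the class $\cl(z_v)$ at all $v\in T$. By (\ref{ecoh}), $e_k(z)$ and $u$ agree at these places. Both lie in $H^1(\cO_S,\mu_2)$, by Proposition~\ref{parity}, so $e_k(z)=u$. The same proposition now gives $\partial u\in2\Pic(\cO_S)$. This contradicts the choice of~$u$.
\end{proof}

\begin{remark}
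For $k_1=\Q$ the proof yields an integer $N$ such that the conjecture fails for $X$ over $\Q(\sqrt{pq})$ whenever $p,q$ are primes with $p\equiv q\equiv1 \bmod N$ and $\big(\frac qp\big)=-1$.

The Brauer class of $u\cup\psi$ is everywhere locally trivial, so it belongs to the Tate--Shafarevich group of $E_k$. It is nonzero, since otherwise $u\cup\psi=\cl(D)$ for a global divisor $D$ of degree zero, and $\Phi_*D$ would have the class $\cl(z_v)$ at every place.
\end{remark}

\begin{theorem}\label{B'}
Let $\ell$ be odd. Every number field has a finite extension $k$ over which there is a geometrically integral variety of dimension $2\ell+1$ with a rational point and an $\ell$-exceptional family of codimension two.
\end{theorem}

\begin{proof}
We work over fields containing $\mu_{\ell^2}$ and fix an isomorphism $\mu_{\ell^2}\cong\Z/\ell^2\Z$. Coefficients are $\Z/\ell\Z$ throughout the proof. We use the Bockstein $\beta$ and Milnor's operation
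\[
Q_1=P^1\beta-\beta P^1
\]
on \'etale cohomology, see \cite[\S2]{SS} for the construction of Steenrod operations. These are natural graded derivations of degrees $1$ and $2\ell-1$. A first Chern class $c$ satisfies $\beta c=0$ and $Q_1c=-\beta(c^\ell)=0$. By the splitting principle, $\beta$ and $Q_1$ kill all polynomials in Chern classes of vector bundles.

\step1 The variety. By \cite[Prop.~15]{Se}, there is a smooth complete intersection $Y$ of dimension $2\ell$ over a number field on which $G=\Z/\ell\Z$ acts linearly and freely. Put $W=Y/G$. Let $\chi\in H^1(W)$ be the class of the covering and $t=\beta\chi$. Then $t=\cl(L)$ for a line bundle $L$ with $L^{\otimes\ell}$ trivial. We claim that
\begin{equation}\label{GS}
H^1(\bar W)=\Z/\ell\Z\cdot\chi,\qquad Q_1\chi=t^\ell\ne0\ \text{ in }H^{2\ell}(\bar W).
\end{equation}
By the weak Lefschetz theorem, the cohomology of $\bar Y$ in degrees $b<2\ell$ is spanned by powers of the hyperplane class, which descends to $W$. This gives the first assertion. It also shows that the rows $b<2\ell$ of the spectral sequence $H^a(G,H^b(\bar Y))\Rightarrow H^{a+b}(\bar W)$ consist of permanent cycles. Hence $H^{2\ell}(G)$ injects into $H^{2\ell}(\bar W)$, and $t^\ell\ne0$. Finally, $Q_1\chi=P^1t=t^\ell$.

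Let $E$ be an elliptic curve and $X=E\times W$. The product of the diagonal of $E$ with $c_1(L)$ is a correspondence $\Phi\in\CH^2(E\times X)$ with $\ell\Phi=0$ and $\Phi_*D=D\times c_1(L)$.

\step2 The family. We choose a number field $k_1$, containing the given one and $\mu_{\ell^2}$, and a set $S_1$ such that the following hold:
\begin{itemize}
\item $X$ is defined over $k_1$ and has a $k_1$-rational point.
\item $E$ and $W$ have smooth projective models $\cE$ and $\cW$ over the ring of $S_1$-integers, $\chi$ extends to $\cW$, and there is $\psi\in H^1(\cE)$ which is nonzero on~$\bar E$.
\item For $\cX=\cE\times\cW$, the map $H^*(\cX)\to H^*(\bar X)$ has a graded linear section which commutes with $\beta$ and $Q_1$ and sends $\psi t$ to $\psi t$.
\end{itemize}
The last condition can be met because $H^*(\bar X)$ is finite and is the direct limit of the groups $H^*(\cX)$ over all $(k_1,S_1)$. By smooth and proper base change, the section splits the derived direct image of $\Z/\ell\Z$ on the base into a sum of shifted constant sheaves. Hence, for every algebra $R$ over the ring of $S_1$-integers, the cup product gives an isomorphism
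\begin{equation}\label{LH}
H^*(\Spec R)\otimes H^*(\bar X)\xrightarrow{\ \sim\ }H^*(\cX_R).
\end{equation}
It is natural in $R$, and $\beta$ and $Q_1$ act on the left hand side by the Leibniz rule.

Let $k$, $S$ and $u$ be given by Lemma~\ref{special}, and let $T$ and $D_v$ be as in Lemmas \ref{T} and \ref{Dv}. By Proposition~\ref{orth}, the family $z_v=\Phi_*D_v$ is orthogonal. It vanishes at the places of $S$, and under (\ref{LH}) we have
\[
\cl(z_v)=u\otimes\psi t\in H^1(k_v)\otimes H^3(\bar X).
\]

\step3 The obstruction. Suppose that $z=\sum n_Z[Z]\in\CH^2(X_k)$ has the class $\cl(z_v)$ at all $v\in T$. Let $\gamma\in K_0(\cX_{\cO_S})$ be the corresponding combination of the structure sheaves of the closures of the $Z$; this makes sense because $\cX_{\cO_S}$ is regular. On $X_k$ we have $c_1(\cO_Z)=0$ and $c_2(\cO_Z)=-[Z]$, see \cite[\S15.3]{Fu}. Thus
\[
\zeta=-c_2(\gamma)\in H^4(\cX_{\cO_S})
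\]
extends $\cl(z)$ and satisfies $\beta\zeta=Q_1\zeta=0$.

We have $H^a(\cO_S)=0$ for $a\ge3$ by \cite[I, 4.10 and II, 2.9]{Mi}. So (\ref{LH}) gives
\[
\zeta=\zeta_0+\zeta_1+\zeta_2,\qquad\zeta_a\in H^a(\cO_S)\otimes H^{4-a}(\bar X).
\]
By the choice of $T$, we have $\zeta_1=u\otimes\psi t$. The components of $\beta\zeta$ and $Q_1\zeta$ in $H^2(\cO_S)\otimes H^*(\bar X)$ give
\begin{equation}\label{twoeq}
\beta(u)\otimes\psi t+(1\otimes\beta)\zeta_2=0,\qquad(1\otimes Q_1)\zeta_2=0.
\end{equation}
Up to sign, $\beta(u)$ is the image of $\partial u$ under the injection $\Pic(\cO_S)/\ell\to H^2(\cO_S)$. It is nonzero because $u$ is special. We apply to $\zeta_2$ a linear form on $H^2(\cO_S)$ with value $1$ on $\beta(u)$. By (\ref{twoeq}), this produces a class $\theta\in H^2(\bar X)$ with
\[
\beta\theta=-\psi t,\qquad Q_1\theta=0.
\]

The operations $\beta$ and $Q_1$ vanish on $H^*(\bar E)$, so they preserve each summand $H^a(\bar E)\otimes H^*(\bar W)$ of $H^*(\bar X)$. By (\ref{GS}), the component of $\theta$ with $a=1$ is $\psi'\chi$ for some $\psi'\in H^1(\bar E)$. The first equation gives $\psi't=\psi t$, hence $\psi'=\psi$. The second one then gives $\psi t^\ell=0$, which contradicts (\ref{GS}) and the K\"unneth formula.
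\end{proof}

\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmB}]
Theorems \ref{A'} and \ref{B'} provide exceptional families of codimension two, in dimensions $3$ and $2\ell+1$ respectively, over a finite extension of the given field. Proposition~\ref{descent} provides such families in the same dimensions over the field itself. The other pairs $(i,d)$ are obtained by taking products with projective spaces, using Lemma~\ref{transfer}.
\end{proof}

\section{Change of the base field}\label{basefield}

It remains to descend the examples without increasing their dimension.

\begin{proposition}\label{descent}
Let $k/k_0$ be a finite extension of number fields. Let $X$ be a geometrically integral $k$-variety of dimension $d$ with a rational point, and let $0<i<d$. If $X$ carries an $\ell$-exceptional family of codimension $i$, then so does some geometrically integral $k_0$-variety of dimension~$d$.
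\end{proposition}

\begin{proof}
We may assume $k\ne k_0$. We regard $X$ as a $k_0$-variety. Its base change to the completion at a place $v$ of $k_0$ is the disjoint union of the $X_{k_w}$ with $w\mid v$, and corestriction preserves local invariants. Hence the given family is still $\ell$-exceptional over $k_0$. By Lemma~\ref{transfer}, it suffices to find a geometrically integral $k_0$-variety $X'$ of dimension $d$ and correspondences $\Gamma$, $\Gamma'$ such that $\Gamma'_*\Gamma_*$ is the identity on $\CH^i(X\otimes_{k_0}K)/\ell$ for all fields $K\supset k_0$. We omit $K$ from the notation.

\step1 The Weil restriction. Let $V$ be the Weil restriction of $X$ from $k$ to $k_0$. It is a geometrically integral $k_0$-variety of dimension $N=d[k:k_0]$. Let $\nu\colon V_k\to V$ and $p\colon V_k\to X$ be the canonical maps. Write $k\otimes_{k_0}k=k\times k'$, the first projection being the multiplication. Then
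\[
X\otimes_{k_0}k=X\amalg X_{k'}.
\]
Let $h\colon X\otimes_{k_0}k\to X$ be the $k$-morphism which is the identity on the first part and is constant on the second, with value a fixed point $P\in X(k)$. It corresponds to a $k_0$-morphism $\iota\colon X\to V$ with $p\circ\iota_k=h$. If $\nu_X\colon X\otimes_{k_0}k\to X$ is the projection, base change along the \'etale map $\nu$ gives
\begin{equation}\label{retract}
\iota^*\nu_*p^*=\nu_{X*}h^*=\mathrm{id},\qquad p_*\nu^*\iota_*=h_*\nu_X^*=\mathrm{id}\qquad\text{on }\CH^i(X).
\end{equation}
Indeed, the constant part of $h$ contributes nothing to $h^*$ because $i>0$, and nothing to $h_*$ because $i<d$.

Over $\bar k_0$, the variety $V$ is the product of the conjugates of $X$, and $\iota$ embeds each conjugate as a coordinate axis. So $\iota$ is birational onto its image $Z$, and $\iota_*[X]=[Z]$.

\step2 A residual intersection. Let $H$ be a very ample divisor on $V$. We choose a multiple $m$ of $\ell$ such that $I_Z((m-1)H)$ is globally generated, where $I_Z$ is the ideal of $Z$. Then the sections of $I_Z(mH)$ define an immersion of $V\smallsetminus Z$. Take $N-d$ general such sections over the infinite field $k_0$. They generate $I_Z(mH)$ at the generic point of $Z$. By Bertini's theorems, their zero locus in $V\smallsetminus Z$ is smooth and geometrically integral of dimension $d$. Its closure $Z'$ therefore satisfies
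\[
[Z]+[Z']=(mH)^{N-d}\equiv0\quad\text{in }\CH_d(V)/\ell.
\]

Let $X'$ be a smooth projective resolution of $Z'$, and let $r\colon X'\to V$ be the induced morphism. We put
\[
\Gamma_*=r^*\nu_*p^*,\qquad\Gamma'_*=-p_*\nu^*r_*.
\]
By the projection formula, $r_*r^*$ is multiplication by $[Z']$, and $\iota_*\iota^*$ is multiplication by $[Z]$. Using (\ref{retract}), we obtain on $\CH^i(X)/\ell$
\[
\Gamma'_*\Gamma_*=(p_*\nu^*\iota_*)(\iota^*\nu_*p^*)=\mathrm{id}.\qedhere
\]
\end{proof}

\begin{thebibliography}{CSZ}

\bibitem[AH]{AH} M.~F. Atiyah and F.~Hirzebruch, \emph{Analytic cycles on complex manifolds}, Topology \textbf{1} (1962), 25--45.

\bibitem[Be]{Be} O.~Benoist, \emph{Steenrod operations and algebraic classes}, arXiv:2209.03685.

\bibitem[BO]{BO} O.~Benoist and J.~C. Ottem, \emph{Failure of the integral Hodge conjecture for threefolds of Kodaira dimension zero}, Comment. Math. Helv. \textbf{95} (2020), 27--35.

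\bibitem[CSZ]{CSZ} S.~Carmeli, M.~Shusterman and S.~Zehavi, \emph{Arithmetic Wu formulas and the generalized Hecke theorem}, arXiv:2606.06008.

\bibitem[CT]{CT} J.-L. Colliot-Th\'el\`ene, \emph{Conjectures de type local-global sur l'image des groupes de Chow dans la cohomologie \'etale}, in: Algebraic $K$-theory (Seattle, 1997), Proc. Sympos. Pure Math. \textbf{67}, Amer. Math. Soc., 1999, 1--12.

\bibitem[De]{De} P.~Deligne, \emph{Le d\'eterminant de la cohomologie}, in: Current trends in arithmetical algebraic geometry, Contemp. Math. \textbf{67}, Amer. Math. Soc., 1987, 93--177.

\bibitem[Fu]{Fu} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[Gr]{Gr} A.~Grothendieck, \emph{Le groupe de Brauer III}, in: Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, 1968, 88--188.

\bibitem[HL]{HL} J.~Haas and M.~L\"uders, \emph{A local to global principle for higher zero-cycles}, arXiv:1903.05184.

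\bibitem[HW]{HW} Y.~Harpaz and O.~Wittenberg, \emph{On the fibration method for zero-cycles and rational points}, Ann. of Math. \textbf{183} (2016), 229--295.

\bibitem[Mi]{Mi} J.~S. Milne, \emph{Arithmetic duality theorems}, 2nd ed., BookSurge, 2006.

\bibitem[Sa1]{Sa1} S.~Saito, \emph{A global duality theorem for varieties over global fields}, in: Algebraic $K$-theory: connections with geometry and topology, Kluwer, 1989, 425--444.

\bibitem[Sa2]{Sa2} S.~Saito, \emph{Some observations on motivic cohomology of arithmetic schemes}, Invent. Math. \textbf{98} (1989), 371--404.

\bibitem[SS]{SS} F.~Scavia and F.~Suzuki, \emph{Non-algebraic geometrically trivial cohomology classes over finite fields}, arXiv:2206.12732.

\bibitem[Se]{Se} J.-P. Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, in: Symposium internacional de topolog\'ia algebraica, Mexico, 1958, 24--53.

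\end{thebibliography}

\end{document}
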